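# Beyond the square-root barrier for the exceptional set in Goldbach's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all but $O_\varepsilon(X^{1/6+\varepsilon})$ even integers up to $X$ are sums of two primes, and that the Hardy–Littlewood asymptotic formula holds for all but $O_\varepsilon(X^{1/3+\varepsilon})$ of them. The best previous exponent was $1/2$, even under the Generalized Riemann Hypothesis. Under the Elliott–Halberstam conjecture we obtain $O_\varepsilon(X^\varepsilon)$. The only non-classical input is the recent zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Let $R(h)$ be the number of ordered pairs of primes with sum $h$, and let $E(X)$ count the even $h\le X$ with $R(h)=0$. Hardy and Littlewood conjectured that, for even $h$,
$$R(h)\sim \mathfrak S(h)\frac{h}{\log^2h},\qquad \mathfrak S(h)=\sum_{r\ge1}\frac{\mu^2(r)c_r(h)}{\varphi(r)^2}\gg1, \tag{1.1}$$
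where $c_r$ is Ramanujan's sum.

The usual approach to $E(X)$ combines Parseval's identity with a minor-arc bound $\sum_{n\le X}\Lambda(n)e(n\theta)\ll X^{\sigma+\varepsilon}$, and gives at best the exponent $2\sigma-1$. Vinogradov's bound has $\sigma=4/5$, and Srivastav [S] made it log-free in essentially its whole range. Maynard, Pandey and Radziwiłł [MPR] reached $\sigma=19/24$, and GRH gives $\sigma=3/4$. The main results on $E(X)$ are as follows.

| Bound for $E(X)$ | Source |
|---|---|
| $X^{1/2+\varepsilon}$ under GRH | Hardy–Littlewood [HL], 1924 |
| $X^{1/2}\log^3X$ under GRH | Goldston [Go] |
| $X^{1-c}$ | Montgomery–Vaughan [MV1] |
| $X^{0.72}$ | Pintz [P] |
| $X^{7/12+\varepsilon}$ | Pintz–Althöfer [PA], 2026 |
| $X^{1/2}\log^{100}X$ | Li–Liu [LL], 2026 |

The last two results use the following theorem, and so do we.

**Theorem Q** (OpenAI [O]). *No Dirichlet $L$-function, including $\zeta(s)$, vanishes in $\operatorname{Re}s>7/8$.*

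Any fixed constant below $1$ in place of $7/8$ would give the same results. We do not use GRH.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every $\varepsilon>0$, all but $O_\varepsilon(X^{1/6+\varepsilon})$ even $h\le X$ satisfy $R(h)\ge c\,\mathfrak S(h)h/\log^2h$. In particular*
$$E(X)\ll_\varepsilon X^{1/6+\varepsilon}.$$
*Likewise, for all but $O_\varepsilon(X^{1/6+\varepsilon})$ positive even $h\le X/2$, there are at least $c\,\mathfrak S(h)X/\log^2X$ primes $p\le X$ with $p+h$ prime.*

**Theorem 2.** *Let $A,\varepsilon>0$. For all but $O_{A,\varepsilon}(X^{1/3+\varepsilon})$ even $h\le X$,*
$$\sum_{p<h}\Lambda(h-p)=\mathfrak S(h)\pi(h)+O\big(h(\log h)^{-A}\big). \tag{1.2}$$
*In particular, (1.1) holds outside a set with counting function $O_\varepsilon(X^{1/3+\varepsilon})$.*

**Theorem 3.** *If the Elliott–Halberstam conjecture holds, then Theorem 2 holds with $X^{\varepsilon}$ in place of $X^{1/3+\varepsilon}$.*

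Thus (1.1) holds for almost all members of *any* set of $X^{1/3+\varepsilon}$ even integers up to $X$. For intervals this was proved by Perelli and Pintz [PP].

Theorem 1 also shows that, for $\phi\in\mathbb Z[x]$ of degree $k$ with positive leading coefficient, $2\phi(n)$ is a sum of two primes for all but $O(N^{k/6+\varepsilon})$ values $n\le N$. For $k=2,3,4$ this improves the exponents $1/2,\,5/8,\,3/4$ of [ACPP].

### The idea

The new ingredient is Proposition 3. Suppose that a sequence $f(x)=\sum_{mn=x}\alpha_m\beta_n$, with $m\asymp M$, has an abnormal correlation with the primes at $U$ different shifts. Informally, the differences of these shifts are near-periods of $f$. If $U>M$, some of them are divisible by any given $m$, and dividing by $m$ gives near-periods $k$ of $\beta$. Multiplying back by *all* $m$ gives a whole progression $\{mk\}$ of near-periods of $f$. An arbitrary set of shifts is thereby replaced by an arithmetic progression, which can be treated with Dirichlet characters.

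The remaining ideas are known:

- forming an exponential sum over the exceptional set, as in Brüdern, Kawada and Wooley [BKW];
- the Ramanujan-sum model for $\Lambda$ of Heath-Brown [HB], which is also the form of Selberg's weights used in [S];
- extracting a small prime by Ramaré's identity, as in Matomäki and Radziwiłł [MR];
- prime minorants built from Type I and II information, as in Harman [Ha] and Ford and Maynard [FM].

## 2. Notation and standard results

Let $X$ be large and $L=\log X$. Put $e(t)=e^{2\pi it}$ and $\hat f(\theta)=\sum_nf(n)e(n\theta)$. Unmarked integrals are over $\mathbb T=\mathbb R/\mathbb Z$. We write $m\sim M$ for $M<m\le2M$, and $\tau$ for the divisor function. An integer is *$y$-rough* if it has no prime factor $\le y$, and $\mathbf 1_y$ is the indicator of such integers.

Fix $0<u\le1/3$ and $0<\delta\le u/20$, and set
$$z=X^u,\qquad Q=X^\delta,\qquad w=X^{1/s_0},\qquad s_0=\frac{\log\log X}{\sqrt{\log\log\log X}}.$$
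Implied constants may depend on $u$, $\delta$ and on fixed exponents of $L$.

We write $F\lesssim G$ for $|F|\le w^{o(1)}G$. The choice of $w$ ensures that $w=X^{o(1)}$ and
$$L\lesssim1,\qquad \tau^*:=\max_{n\le 4X}\tau(n)\lesssim1,\qquad (\delta s_0)^{-\delta s_0/2}\ll_B L^{-B}\ \text{ for all }B. \tag{2.1}$$
The middle bound follows from $\log\tau^*\ll L/\log L$.

We use five standard facts.

**(F1)** For $\chi$ modulo $k$, real $t$ and $y\ge2$,
$$\sum_{n\le y}\Lambda(n)\chi(n)n^{it}=1_{\chi=\chi_0}\frac{y^{1+it}}{1+it}+O\big(y^{7/8}\log^3(ky(2+|t|))\big).$$
This follows from Theorem Q by Perron's formula, truncated at height about $y$ and shifted to $\operatorname{Re}s=7/8+1/\log y$. It is our only use of Theorem Q.

**(F2)** (Vinogradov; [IK, Theorem 13.6].) If $(a,q)=1$ and $|\theta-a/q|\le q^{-2}$, then
$$\sum_{n\le X}\Lambda(n)e(n\theta)\ll\big(Xq^{-1/2}+X^{4/5}+(Xq)^{1/2}\big)L^4.$$

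**(F3)** ([Ga]; [Mo, Theorem 6.4].) For $T\ge1$,
$$\sum_{\chi\bmod k}\int_{-T}^T\Big|\sum_{n\le N}a_n\chi(n)n^{it}\Big|^2dt\ll(kT+N)\sum_n|a_n|^2.$$

**(F4)** (Fundamental lemma; [K, Theorem 19.1].) For $s\ge2$ there are weights $\mu^\pm$ with $|\mu^\pm|\le1$, supported on integers $r\le w^s$ composed of primes $\le w$, such that
$$\sum_{r\mid l}\mu^-(r)\le\mathbf 1_w(l)\le\sum_{r\mid l}\mu^+(r),\qquad \sum_r\frac{\mu^+(r)-\mu^-(r)}r\ll s^{-s/2}.$$

**(F5)** (Buchstab; [MV2, Theorem 7.11].) Uniformly for $z^2\le y\le z^6$,
$$\sum_{n\le y}\mathbf 1_z(n)=\Big(\omega\Big(\frac{\log y}{\log z}\Big)+o(1)\Big)\frac y{\log z}.$$
Here $\omega$ is continuous, $\omega(t)=1/t$ on $[1,2]$, and $(t\omega(t))'=\omega(t-1)$ for $t>2$.

## 3. The model, and averages over a set of shifts

Define
$$\Lambda_Q(m)=\sum_{r\le Q}\frac{\mu(r)}{\varphi(r)}c_r(m),\qquad g=(\Lambda-\Lambda_Q)1_{[1,X]}.$$

**Lemma 1.** *We have $g(m)\ll\tau(m)L^2$, $\ \|g\|_2^2\ll XL^7$, and $\|\hat g\|_\infty\ll X^{1-\delta/3}$.*

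*Proof.* The first two bounds follow from $|c_r(m)|\le(r,m)$.

For the third, write $\theta=a/q+\xi$ with $(a,q)=1$, $q\le X/Q$ and $|\xi|\le Q/(qX)$. With $T_X(\xi)=\sum_{n\le X}e(n\xi)$,
$$\sum_{m\le X}\Lambda_Q(m)e(m\theta)=\sum_{r\le Q}\frac{\mu(r)}{\varphi(r)}\sum_{\substack{b\bmod r\\(b,r)=1}}T_X(\theta-b/r).$$
At most one fraction $b/r$ lies at distance less than $1/(2Q^2)$ from $\theta$. The others contribute $O(Q^3)$.

If $q\le Q$, the close fraction is $a/q$. By (F1) and partial summation, its contribution equals $\sum_{m\le X}\Lambda(m)e(m\theta)+O(Q^2X^{7/8}L^3)$.

If $q>Q$, the sum with $\Lambda$ is $O(XQ^{-1/2}L^4)$ by (F2). A close fraction satisfies $\|\theta-b/r\|\ge1/(2qr)$, so it contributes $O(qr/\varphi(r))=O(XL/Q)$. ∎

Let $\mathcal H$ be any set of $U\ge1$ integers in $[1,X]$. For a function $f$ on the positive integers put
$$C_f(h)=\sum_{n\ge1}f(n)g(h-n),\qquad \mathcal N(f)=\frac1U\sum_{h\in\mathcal H}|C_f(h)|.$$
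The seminorm $\mathcal N$ depends only on the values of $f$ on $[1,X]$, and trivially
$$\mathcal N(f)\le\|f1_{[1,X]}\|_2\|g\|_2. \tag{3.1}$$

Suppose that $f$ has finite support. Choose $|\epsilon_h|=1$ with $\epsilon_hC_f(h)=|C_f(h)|$, and put
$$W(\theta)=\Big|\frac1U\sum_{h\in\mathcal H}\epsilon_he(-h\theta)\Big|^2=\sum_{|l|\le X}\nu(l)e(l\theta).$$
Since $C_f(h)=\int\hat f(\theta)\hat g(\theta)e(-h\theta)\,d\theta$, we have
$$\mathcal N(f)\le\int|\hat f\hat g|\,W^{1/2}. \tag{3.2}$$
Clearly $0\le W\le1$, $\nu(0)=1/U$ and $\sum_l|\nu(l)|\le1$. Hence, for every $M$,
$$\sum_{m\sim M}\nu(0)\le\frac{2M}U,\qquad \sum_{m\sim M}\sum_{k\ne0}|\nu(mk)|\le\tau^*. \tag{3.3}$$
We shall also use the non-negative functions
$$\Phi_m(\psi)=\frac1m\sum_{j\bmod m}W\Big(\frac{\psi+j}m\Big)=\sum_k\nu(mk)e(k\psi). \tag{3.4}$$

## 4. The Type I estimate

**Proposition 2.** *Suppose that $U\ge X^\delta$ and $D\le X^{1/2-\delta}U^{1/2}$. If $f(n)=\sum_{d\mid n,\,d\le D}a_d$ with $|a_d|\le1$, then $\mathcal N(f)\lesssim X^{1-\delta/12}$.*

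*Proof.* Truncate $f$ to $[1,X]$. If $a/d$ is the multiple of $1/d$ nearest to $\theta$, then
$$\sum_{l\le X/d}e(dl\theta)\ll\min\Big(\frac Xd,\frac1{\|d\theta\|}\Big)\ll\frac{X/d}{1+X\|\theta-a/d\|}.$$
Reducing the fractions to lowest terms gives
$$|\hat f(\theta)|\ll L\sum_{P}\frac XPF_P(\theta),\qquad F_P(\theta)=\sum_{q\sim P}\sum_{\substack{a\bmod q\\(a,q)=1}}\frac1{1+X\|\theta-a/q\|},$$
where $P$ runs over the powers of $2$ in $[1/2,D]$.

The fractions in $F_P$ are $1/(4P^2)$-separated. Thus $F_P\lesssim1+P^2/X$ and $\int F_P\lesssim P^2/X$. By (3.3) and (3.4), uniformly in $\xi$,
$$\sum_{q\sim P}\sum_{a\bmod q}W(a/q+\xi)=\sum_{q\sim P}q\,\Phi_q(q\xi)\lesssim P(1+P/U).$$
Therefore $\int F_PW\lesssim(P/X)(1+P/U)$.

We now use (3.2). By Lemma 1, each $P\le X^{\delta/6}$ contributes $\lesssim P\|\hat g\|_\infty\ll X^{1-\delta/6}$. By Cauchy–Schwarz, each larger $P$ contributes
$$\lesssim\frac XP\|g\|_2\Big(\int F_P^2W\Big)^{1/2}\lesssim X\Big(\frac1P+\frac1U+\frac PX+\frac{P^2}{XU}\Big)^{1/2}\ll X^{1-\delta/12}.$$
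In the last step we used $U\le X$, which gives $P\le X^{1-\delta}$. ∎

## 5. The Type II estimate

### 5.1. From arbitrary shifts to progressions

Given $M\ge1$ and a positive integer $k$, let
$$\mathfrak B_k=\{\theta\in\mathbb T:\|k\theta\|\le1/(4M)\}.$$

**Proposition 3.** *Let $1\le M\le X$ and*
$$f(x)=\sum_{\substack{mn=x\\ m\sim M}}\alpha_m\beta_n,$$
*where $|\alpha_m|\le1$ and $\beta$ has finite support. For every $\eta>0$,*
$$\mathcal N(f)\le\pi\Big(\frac{2M}U+\eta\Big)^{1/2}M^{1/2}\|\beta\|_2\|g\|_2+\frac{\tau^*}\eta\max_{1\le k\le X/M}\int_{\mathfrak B_k}|\hat f\hat g|.$$

*Proof.* Put
$$\Phi(\psi)=\sum_{m\sim M}\Phi_m(\psi)=\sum_{|k|\le X/M}b(k)e(k\psi).$$
By (3.3), $0<b(0)\le2M/U$ and $\sum_{k\ne0}|b(k)|\le\tau^*$. In particular $\Phi$ is a non-zero, non-negative trigonometric polynomial, so it is positive outside a finite set.

Since $\hat f(\theta)=\sum_{m\sim M}\alpha_m\hat\beta(m\theta)$, Cauchy–Schwarz gives, for almost all $\theta$,
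$$|\hat f(\theta)|^2\le\Big(\sum_{m\sim M}\Phi(m\theta)\Big)\Big(\sum_{m\sim M}\frac{|\hat\beta(m\theta)|^2}{\Phi(m\theta)}\Big). \tag{5.1}$$

For any measurable $F\ge0$ on $\mathbb T$ we have $\int F(m\theta)W(\theta)\,d\theta=\int F\,\Phi_m$. So the second factor in (5.1) satisfies
$$\int W(\theta)\sum_{m\sim M}\frac{|\hat\beta(m\theta)|^2}{\Phi(m\theta)}\,d\theta=\int\frac{|\hat\beta|^2}\Phi\sum_{m\sim M}\Phi_m=\|\beta\|_2^2. \tag{5.2}$$

For the first factor, let $K(x)=(\sin\pi x/\pi x)^2$. Then $K(m/4M)\ge4/\pi^2$ for $m\sim M$. Poisson summation gives
$$\sum_{m\in\mathbb Z}K(m/4M)e(m\psi)=4M\max(0,1-4M\|\psi\|).$$
Because $\Phi\ge0$, it follows that
$$\sum_{m\sim M}\Phi(m\theta)\le\frac{\pi^2}4\sum_{m\in\mathbb Z}K(m/4M)\Phi(m\theta)\le\pi^2M\Big(\frac{2M}U+V(\theta)\Big), \tag{5.3}$$
where
$$V(\theta)=\sum_{k\ne0}|b(k)|\,1_{\mathfrak B_{|k|}}(\theta).$$

Combining (5.1)–(5.3), we get
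$$\int_{V\le\eta}|\hat f|^2W\le\pi^2M\Big(\frac{2M}U+\eta\Big)\|\beta\|_2^2.$$
By Cauchy–Schwarz, the part of the integral in (3.2) with $V\le\eta$ is at most the first term claimed. Where $V>\eta$ we have $W^{1/2}\le1\le V/\eta$, which gives the second term. ∎

### 5.2. The sets $\mathfrak B_k$

We need a variant of Gallagher's lemma [Ga].

**Lemma 4.** *If $\sigma$ is a complex measure on $[Y,4Y]$ and $T\ge1$, then*
$$\int_{|\xi|\le T/Y}\Big|\int_{[Y,4Y]} e(x\xi)\,d\sigma(x)\Big|^2d\xi\ll\frac1Y\int_{\mathbb R}\Big|\int_{[Y,4Y]} x^{it}\,d\sigma(x)\Big|^2\frac{dt}{1+t^2/T^2}.$$

*Proof.* Let $H$ be supported on $|\xi|\le T/Y$ with $\|H\|_2=1$, and put $\check H(x)=\int_{\mathbb R}H(\xi)e(x\xi)\,d\xi$. By Plancherel, $\|\check H\|_2=1$ and $\|\check H'\|_2\le2\pi T/Y$.

Fix a smooth $\phi_0$, supported in $[1/2,5]$ and equal to $1$ on $[1,4]$. Put $\phi(v)=\phi_0(e^v/Y)\check H(e^v)$. Then $\|\phi\|_2^2\ll1/Y$ and $\|\phi'\|_2^2\ll T^2/Y$. Hence $\phi(v)=\int_{\mathbb R}\tilde\phi(t)e^{itv}\,dt$ with
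$$\int_{\mathbb R}|\tilde\phi(t)|^2(1+t^2/T^2)\,dt\ll1/Y.$$
On $[Y,4Y]$ we have $\check H(x)=\int_{\mathbb R}\tilde\phi(t)x^{it}\,dt$. Integrate this against $\sigma$, apply Cauchy–Schwarz in $t$, and take the supremum over $H$. ∎

**Proposition 5.** *Let $w\le M\le U/w$, and let $I\subset(M,2M]$ be an interval. Let $\beta$ be supported on $w$-rough integers, with $|\beta_n|\le\tau(n)$. Put*
$$f(x)=\sum_{\substack{pn=x\\p\in I}}\beta_n,$$
*where $p$ is prime. Then $\mathcal N(f)\lesssim Xw^{-1/24}$.*

*Proof.* We may restrict $\beta$ to $n\le X/M$, so that $M\|\beta\|_2^2\lesssim X$. By Proposition 3 with $\eta=w^{-1/12}$, it suffices to prove
$$\int_{\mathfrak B_k}|\hat f\hat g|\lesssim Xw^{-1/8}\qquad(1\le k\le X/M). \tag{5.4}$$

*Reductions.* The function $f$ is $\lesssim1$ and is supported on $w$-rough integers up to $2X$. Only $O(XL/w)$ of these share a prime factor with $k$. By Cauchy–Schwarz and Parseval, deleting them changes the left side of (5.4) by $\lesssim Xw^{-1/2}$.

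So we may impose $p\nmid k$ and $(n,k)=1$. After a dyadic decomposition we may also assume that $n\sim N$, with $1/2\le N\le X/M$. Put
$$Y=MN\le X,\qquad T=\frac X{kM}\ge1.$$
The set $\mathfrak B_k$ consists of the points $a/k+\xi$ with $a$ modulo $k$ and $|\xi|\le1/(4kM)$. Note that $1/(4kM)\le T/Y$.

*Expansion in characters.* Let $G(\chi,a)=\sum_{b\bmod k}\bar\chi(b)e(ab/k)$. For $(x,k)=1$ and every $a$,
$$e(ax/k)=\frac1{\varphi(k)}\sum_{\chi\bmod k}G(\chi,a)\chi(x).$$
Moreover $G(\chi_0,a)=c_k(a)$, and
$$\sum_{a\bmod k}G(\chi,a)\overline{G(\chi',a)}=k\varphi(k)1_{\chi=\chi'},\qquad \sum_{a\bmod k}|c_k(a)|\le\tau(k)\varphi(k). \tag{5.5}$$
The last bound holds because $|c_k(a)|\le\varphi(k)/\varphi(q)$ when $a/k$ has reduced denominator $q$.

Define measures $\sigma_\chi$ on $[Y,4Y]$ by their action on continuous functions:
$$\sigma_\chi(\phi)=\sum_n\beta_n\chi(n)\Big(\sum_{p\in I}\chi(p)\phi(pn)-1_{\chi=\chi_0}\int_I\frac{\phi(yn)}{\log y}\,dy\Big).$$
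Write $\hat\sigma_\chi(\xi)$ for the value at $\phi(x)=e(x\xi)$. Then
$$\hat f\Big(\frac ak+\xi\Big)=\frac{c_k(a)}{\varphi(k)}J(\xi)+\frac1{\varphi(k)}\sum_\chi G(\chi,a)\hat\sigma_\chi(\xi), \tag{5.6}$$
where
$$J(\xi)=\sum_n\beta_n\int_I\frac{e(yn\xi)}{\log y}\,dy.$$

*The first term.* Integration by parts gives $J(\xi)\lesssim\min(Y,|\xi|^{-1})$. By (5.5), the first term of (5.6) has $L^1(\mathfrak B_k)$-norm $\lesssim1$. Its contribution to (5.4) is therefore $\lesssim\|\hat g\|_\infty\ll X^{1-\delta/3}$.

*The second term.* By (5.5) and Lemma 4, the square of its $L^2(\mathfrak B_k)$-norm is
$$\ll\frac k{\varphi(k)Y}\sum_\chi\int_{\mathbb R}|A_\chi(t)B_\chi(t)|^2\frac{dt}{1+t^2/T^2}, \tag{5.7}$$
where
$$A_\chi(t)=\sum_{p\in I}\chi(p)p^{it}-1_{\chi=\chi_0}\int_I\frac{y^{it}}{\log y}\,dy,\qquad B_\chi(t)=\sum_{n\sim N}\beta_n\chi(n)n^{it}.$$
By (F1) and partial summation, $A_\chi(t)\ll M^{7/8}\log^3(X(2+|t|))$ for all $\chi$ and $t$.

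Split the integral at $|t|=2^jT$ for $j\ge0$, and apply (F3). Since $kT=X/M\ge N$, the expression (5.7) is
$$\lesssim\frac{M^{7/4}}Y\sum_{j\ge0}\frac{(L+j)^6}{4^j}(2^jkT+N)N\lesssim XM^{-1/4}.$$
By Cauchy–Schwarz, the second term contributes $\lesssim XM^{-1/8}\le Xw^{-1/8}$. This proves (5.4). ∎

## 6. Sifted divisor sums

By EH we mean the statement that, for all $B,\varepsilon>0$,
$$\sum_{d\le X^{1-\varepsilon}}\max_{y\le X}\max_{(a,d)=1}\Big|\sum_{\substack{m\le y\\m\equiv a\ (d)}}\Lambda(m)-\frac y{\varphi(d)}\Big|\ll_{B,\varepsilon}XL^{-B}.$$
We also record that, since $\varphi(r)\gg r^{3/4}$,
$$\sum_{r>Q}\frac{|c_r(h)|}{\varphi(r)^2}\ll\sum_{d\mid h}d\sum_{\substack{r>Q\\d\mid r}}r^{-3/2}\ll\tau(h)Q^{-1/2}. \tag{6.1}$$

**Proposition 6.** *Let $\lambda_d\ll1$ be supported on $z$-rough integers $d\le D$, and put*
$$\rho(n)=\mathbf 1_z(n)\sum_{d\mid n}\lambda_d. \tag{6.2}$$
*Fix $A>0$, and let $U$ be the number of integers $h\in[1,X]$ with $|C_\rho(h)|>XL^{-A}$. For large $X$:*

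(a) *$U<X^{4\delta}\max(z,D^2/X)$.*

(b) *If EH holds and $D\le X/z$, then $U<X^{4\delta}z$.*

*Proof.* Suppose the stated bound fails, and let $\mathcal H$ be the set of these $h$. We show that $\mathcal N(\rho)\ll_B XL^{-B}$ for every $B$, which is a contradiction. For this we may normalise so that $|\lambda_d|\le1$. In both cases $z\le U/w$ and $DX^\delta\le X^{1-\delta}$.

Take $\mu^\pm$ from (F4) with $s=\delta s_0$, so that $w^s=X^\delta$. Put $\vartheta(l)=\sum_{r\mid l}\mu^+(r)$. Writing $*$ for Dirichlet convolution, we have
$$\rho=\lambda*\mathbf 1_z=f_1-f_2-f_3,$$
where
$$f_1=\lambda*\vartheta,\qquad f_2=\lambda*(\vartheta-\mathbf 1_w),\qquad f_3=\lambda*(\mathbf 1_w-\mathbf 1_z).$$

*The function $f_2$.* By (F4) and (2.1), for every $B$,
$$\sum_{n\le X}|f_2(n)|\ll\sum_{d\le D}\Big(\frac Xd\,s^{-s/2}+X^\delta\Big)\ll_BXL^{-B}.$$
An integer $n\le X$ has $O(1)$ divisors that are $z$-rough. Hence $f_2(n)\ll\tau(n)$ and $\sum_{n\le X}|f_2(n)|^3\ll XL^7$. By Cauchy–Schwarz, $\sum_{n\le X}|f_2(n)|^2\ll_BXL^{-B}$ for every $B$. Now apply (3.1).

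*The function $f_3$.* Let $j(m)$ be the number of distinct primes in $(w,z]$ dividing $m$. Ramaré's identity
$$\mathbf 1_w(l)-\mathbf 1_z(l)=\sum_{\substack{pm=l\\w<p\le z}}\frac{\mathbf 1_w(m)}{1+j(m)}$$
holds unless $l$ is divisible by the square of a prime exceeding $w$. Consequently, for all but $O(X/w)$ integers $x\le X$,
$$f_3(x)=\sum_{\substack{pn=x\\w<p\le z}}\beta_n,\qquad \beta_n=\sum_{dm=n}\frac{\lambda_d\mathbf 1_w(m)}{1+j(m)}.$$
The excluded integers contribute $\lesssim X/w$ to $\mathcal N(f_3)$. The sequence $\beta$ is supported on $w$-rough integers, and $|\beta_n|\le\tau(n)$. Splitting $(w,z]$ dyadically and applying Proposition 5 gives $\mathcal N(f_3)\lesssim Xw^{-1/24}$.

*The function $f_1$.* We have $f_1(n)=\sum_{d\mid n}a_d$, where $a=\lambda*\mu^+$ is supported on $d\le DX^\delta$. Also $|a_d|\le1$, because $\lambda$ and $\mu^+$ involve disjoint sets of primes.

In case (a) we have $DX^\delta\le X^{1/2-\delta}U^{1/2}$, so Proposition 2 applies.

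In case (b), summing geometric series gives
$$\sum_{\substack{m<h\\m\equiv h\ (d)}}\Lambda_Q(m)=\frac hd\sum_{\substack{r\mid d\\r\le Q}}\frac{\mu(r)c_r(h)}{\varphi(r)}+O(Q^2).$$
Without the condition $r\le Q$, the main term would equal $1_{(h,d)=1}h/\varphi(d)$. By (6.1), the total error from this replacement and from the $O$-term, summed over $d\le DX^\delta$, is
$$\lesssim XQ^{-1/2}+DX^\delta Q^2\ll X^{1-\delta/2}.$$
If $(h,d)>1$, the corresponding sum of $\Lambda$ is $O(L^2)$. Hence EH gives $C_{f_1}(h)\ll_BXL^{-B}$ for every $h\le X$. ∎

It remains to evaluate correlations with the model.

**Lemma 7.** *Let $\rho$ be bounded on $[1,X]$ and supported on $z$-rough integers. Suppose that, uniformly in $m$, the function $p\mapsto\rho(mp)$ has total variation $O(1)$ on the primes $p\le X/m$ that exceed all prime factors of $m$. Then, for some $c=c(u,\delta)>0$ and all $1\le h,y\le X$,*
$$\sum_{n\le y}\rho(n)\Lambda_Q(h\pm n)=\mathfrak S(h)\sum_{n\le y}\rho(n)+O(X^{1-c}).$$

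*Proof.* Let $\chi$ be non-principal modulo $r\le Q$. There are $O(X/z)$ non-squarefree $z$-rough integers up to $X$. Write every other $z$-rough $n>1$ as $mp$, where $p$ is its largest prime factor, so that $m\le X/z$. By (F1) and partial summation,
$$\sum_{n\le y}\rho(n)\chi(n)\lesssim\frac Xz+\sum_{m\le X/z}(X/m)^{7/8}\ll Xz^{-1/8}.$$
Since $r<z$, the function $\rho$ is supported on the reduced classes modulo $r$, and it is equidistributed among them with this error. Also
$$\sum_{\substack{b\bmod r\\(b,r)=1}}c_r(h\pm b)=\mu(r)c_r(h).$$
So the sum in the lemma equals
$$\sum_{r\le Q}\frac{\mu^2(r)c_r(h)}{\varphi(r)^2}\sum_{n\le y}\rho(n),$$
up to an error $\lesssim Q^2Xz^{-1/8}\le X^{1-u/40}$. Complete the series using (6.1). ∎

## 7. Proof of Theorem 1

Take $u=1/6$ and $\delta=\min(\varepsilon/4,1/120)$. Put $x(n)=\log n/\log z$ and $\kappa=10^{-4}$, and define
$$\gamma(t)=\begin{cases}t-2,&2\le t<3-\kappa,\\ t-3,&3\le t\le7/2,\\0,&\text{otherwise.}\end{cases}$$
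Define $\lambda$ on $z$-rough integers by
$$\lambda_1=1,\qquad\lambda_p=-1\ \text{ if }x(p)\le3,\qquad\lambda_{pp'}=\gamma(x(pp'))\ \text{ if }p\ne p',$$
and $\lambda_d=0$ otherwise. It is supported on $d\le D=X^{7/12}$. Let $\rho$ be given by (6.2).

**Lemma 8.** *If $n$ is squarefree and $X^{1-\kappa/6}\le n\le X$, then $\rho(n)\le1_{n\text{ prime}}$.*

*Proof.* We may assume that $n=p_1\cdots p_k$ is $z$-rough. The numbers $x_i=x(p_i)$ exceed $1$, and their sum $v$ lies in $[6-\kappa,6]$. Hence $k\le5$, and
$$\rho(n)=1-\#\{i:x_i\le3\}+\sum_{i<j}\gamma(x_i+x_j).$$
Note that $0\le\gamma(t)\le\min(1,t-2)$ for $t\ge2$.

- **$k=1$.** Here $\rho(n)=1$.

- **$k=2$.** Some $x_i$ is at most $3$, and $\gamma(v)=0$. So $\rho(n)\le0$.

- **$k=3$.** If all $x_i\le3$, every pair sum is at least $3-\kappa$, so $\rho(n)\le-2+3/2$. If some $x_i>3$, the two pair sums containing it exceed $4$, so $\rho(n)\le-1+1$.

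- **$k=4$.** All $x_i$ are below $3$. The six pairs form three complementary couples, with sums $t\le t'$ and $t+t'=v$. Since $t\le3$ and $t'\ge3-\kappa/2$, we have $\gamma(t')\le\max(0,t'-3)\le3-t$. Thus $\gamma(t)+\gamma(t')\le1$, and $\rho(n)\le-3+3$.

- **$k=5$.** All $x_i$ are below $3$, so $\rho(n)\le-4+\sum_{i<j}(x_i+x_j-2)=4v-24\le0$. ∎

**Lemma 9.** *There is an absolute constant $C>0$ such that, uniformly for $X/3\le y\le X$,*
$$\sum_{n\le y}\rho(n)=(C+o(1))\frac y{\log z}.$$

*Proof.* Put
$$\ell(t)=\frac12\int_1^{t-1}\frac{da}{a(t-a)}=\frac{\log(t-1)}t.$$
Since $\rho=\lambda*\mathbf 1_z$, (F5) and the prime number theorem give the asymptotic formula with
$$C=\omega(6)-\int_1^3\omega(6-t)\frac{dt}t+\int_2^{7/2}\gamma(t)\ell(t)\omega(6-t)\,dt.$$

We first show that
$$\omega(t)\ge0.555\quad(t\ge5/2),\qquad\omega(t)\le0.565\quad(t\ge3). \tag{7.1}$$
On $[2,3]$ we have $\omega(t)=(1+\log(t-1))/t$. This function increases from $\omega(2)=1/2$, through $\omega(5/2)=0.562\ldots$, to its maximum $0.567\ldots$. It then decreases to $\omega(3)=0.564\ldots$. For $t\ge3$,
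$$t\omega(t)=1+\log2+\int_2^{t-1}\omega(a)\,da.$$
For $3\le t\le7/2$ this is at least $1.693+(t-3)/2\ge0.555t$. For $3\le t\le4$ it gives
$$t\omega(t)-0.565t\le(1+\log2-1.695)+\tfrac12(0.568-0.565)<0.$$
By the equation $(t\omega(t))'=\omega(t-1)$, a constant upper or lower bound that holds on an interval of length $1$ holds for all larger $t$. This proves (7.1).

Next, $\ell$ is concave on $[2,7/2]$, because $\log(t-1)<1$ there and
$$\ell''(t)=-\frac1{t(t-1)^2}-\frac2{t^2(t-1)}+\frac{2\log(t-1)}{t^3}<0.$$
We have $\ell(2)=0$, $\ell(5/2)>0.162$, $\ell(3)>0.231$ and $\ell(7/2)>0.261$. Bounding $\ell$ below by its linear interpolant at these four points gives
$$\int_2^{7/2}\gamma(t)\ell(t)\,dt\ge\frac{3\ell(5/2)+3\ell(3)+\ell(7/2)}{12}-\kappa>0.12-\kappa.$$
Therefore
$$C\ge0.555\,(1.12-\kappa)-0.565\log3>0.6215-0.6208>0.\qquad∎$$

**Sums of primes.** We have $\max(z,D^2/X)=X^{1/6}$. By Proposition 6(a), $|C_\rho(h)|\le XL^{-2}$ for all but at most $X^{1/6+\varepsilon}$ integers $h\le X$.

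The function $\rho$ satisfies the hypotheses of Lemma 7, because $\gamma$ has bounded variation and $z$-rough integers up to $X$ have $O(1)$ divisors. So for every non-exceptional even $h\in(X/2,X]$, Lemmas 7 and 9 give
$$\sum_{n<h}\rho(n)\Lambda(h-n)=(6C+o(1))\,\mathfrak S(h)\frac hL.$$
By Lemma 8, the inequality $\rho(n)\le1_{n\text{ prime}}$ fails for only $O(X^{1-\kappa/6})$ integers $n\le X$. Proper prime powers $h-n$ contribute $O(X^{1/2}L)$. Hence
$$L\cdot R(h)\ge(6C+o(1))\,\mathfrak S(h)\frac hL.$$
Summing the number of exceptions over dyadic ranges proves the first assertion.

**Differences of primes.** Replace $C_f(h)$ throughout by
$$\sum_{n\ge1}f(n)g(n+h)=\int\hat f(\theta)\overline{\hat g(\theta)}e(h\theta)\,d\theta.$$
This again depends only on the values of $f$ on $[1,X]$, and (3.1) and (3.2) still hold, with $e(h\theta)$ in the definition of $W$. So Proposition 6(a) holds with the same proof. For even $h\le X/2$, apply Lemmas 7 and 9 with $y=X-h$ and conclude as above. ∎

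## 8. Proofs of Theorems 2 and 3

Let $B_j$ be the Bernoulli numbers, so that
$$\sum_{0\le j<k}\binom kjB_j=1_{k=1}\qquad(k\ge1).$$
Put $D=X/z$. Let $\lambda_d=B_j$ if $d\le D$ is a product of $j$ distinct primes exceeding $z$, and let $\lambda_d=0$ otherwise. Since $j\le1/u$, these coefficients are bounded. Define $\rho$ by (6.2).

If $n\in(D,X]$ is squarefree and $z$-rough, then its divisors up to $D$ are exactly its proper divisors. Hence $\rho(n)=1_{n\text{ prime}}$ for such $n$. Let $\rho_0$ be the indicator of the primes exceeding $z$. Then $\rho=\rho_0$ at all but $O(X/z)$ integers up to $X$, and so
$$C_\rho(h)-C_{\rho_0}(h)\lesssim X/z.$$
Applying Lemma 7 to $\rho_0$, we obtain, for some $c>0$ and all $h\le X$,
$$\sum_{p<h}\Lambda(h-p)=\mathfrak S(h)\pi(h)+C_\rho(h)+O(X^{1-c}).$$

For Theorem 2, take $u=1/3$ and $\delta=\min(\varepsilon/4,1/60)$. Then $\max(z,D^2/X)=X^{1/3}$. By Proposition 6(a), formula (1.2) holds for all but at most $X^{1/3+\varepsilon}$ values $h\in(X/2,X]$.

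For Theorem 3, take $u=\min(\varepsilon/2,1/3)$ and $\delta=u/20$. By Proposition 6(b), there are at most $X^\varepsilon$ exceptions in $(X/2,X]$.

In both cases we sum over dyadic ranges. Finally, (1.2) with $A=2$ implies (1.1). Indeed, the terms in which $h-p$ is a proper prime power or is below $h/\log^3h$ contribute $o(h/\log h)$, and in the other non-zero terms $\Lambda(h-p)\sim\log h$. ∎

## References

[ACPP] I. Althöfer, D. Chen, A. Perelli, J. Pintz, *The exceptional set of Goldbach numbers among polynomial values*, arXiv:2611.09386.

[BKW] J. Brüdern, K. Kawada, T. D. Wooley, *Additive representation in thin sequences, II: the binary Goldbach problem*, Mathematika 47 (2000).

[FM] K. Ford, J. Maynard, *On the theory of prime producing sieves*, arXiv:2407.14368.

[Ga] P. X. Gallagher, *A large sieve density estimate near σ = 1*, Invent. Math. 11 (1970).

[Go] D. A. Goldston, *On Hardy and Littlewood's contribution to the Goldbach conjecture*, Proc. Amalfi Conference on Analytic Number Theory, 1992.

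[Ha] G. Harman, *Prime-Detecting Sieves*, Princeton University Press, 2007.

[HB] D. R. Heath-Brown, *The ternary Goldbach problem*, Rev. Mat. Iberoamericana 1 (1985).

[HL] G. H. Hardy, J. E. Littlewood, *Some problems of "Partitio Numerorum" V*, Proc. London Math. Soc. (2) 22 (1924).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[K] D. Koukoulopoulos, *The Distribution of Prime Numbers*, AMS, 2019.

[LL] H. Li, Z. Liu, *Fourth moments of prime exponential sums and exceptional sets for sums and differences of primes*, arXiv:2610.26756.

[Mo] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227, Springer, 1971.

[MPR] J. Maynard, M. Pandey, M. Radziwiłł, *Exponential sums over primes*, arXiv:2608.14777.

[MR] K. Matomäki, M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).

[MV1] H. L. Montgomery, R. C. Vaughan, *The exceptional set in Goldbach's problem*, Acta Arith. 27 (1975).

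[MV2] H. L. Montgomery, R. C. Vaughan, *Multiplicative Number Theory I*, Cambridge University Press, 2007.

[O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane Re s > 7/8*, preprint, 30 September 2026.

[P] J. Pintz, *A new explicit formula in the additive theory of primes with applications II*, arXiv preprint, 2018.

[PA] J. Pintz, I. Althöfer, *The Goldbach exceptional set: an exponent of 7/12 and conditional refinements*, arXiv:2610.15559.

[PP] A. Perelli, J. Pintz, *On the exceptional set for Goldbach's problem in short intervals*, J. London Math. Soc. (2) 47 (1993).

[S] P. Srivastav, *Log-free bounds on exponential sums over primes*, arXiv preprint, May 2025.
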